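\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,microtype}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{\bfseries Example}
\newtheorem{nota}[thm]{\bfseries Notation}
\newtheorem{rem}[thm]{\bfseries Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathit{GL}}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Hom}{Hom}
\renewcommand{\le}{\leqslant}
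\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Unimodular configurations and $K_8(\Z)$]{Unimodular configurations,
Steinberg homology of $\GL_N(\Z)$ and the vanishing of $K_8(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{19D50, 11F75, 20J06, 05B35}
\keywords{Steinberg modules, totally unimodular matrices, modular groups,
K-theory of integers}

\begin{abstract}
We use the Euclidean algorithm to show that unimodular configurations of vectors
give the first five terms of a resolution of the Steinberg module of $\GL_N(\Z)$.
The symmetries of these configurations then yield a proof that $K_8(\Z)=0$ which
needs neither Voronoi's reduction theory nor a computer.
\end{abstract}

\maketitle

Let $\St_N$ be the Steinberg module of $\GL_N(\Z)$. The aim of this paper is to
give a short proof of the theorem of Dutour Sikiri\'c, Elbaz-Vincent, Kupers and
Martinet \cite{DEKM} that $K_8(\Z)=0$ (Theorem \ref{K8} below). Torsion at the
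primes $2,3,5,7$ is ruled out by general results. For the other primes, Quillen's
rank filtration reduces the theorem to the vanishing, after inverting $2,3,5,7$,
of the nine groups
\[
H_{9-N}\big(\GL_N(\Z);\St_N\big),\qquad 1\le N\le 9 .
\]
The difficulty lies in the ranks $N\ge5$. In \cite{DEKM} the ranks $8$ and $9$
are treated by enumerating Voronoi cells. They can also be obtained from results
of Church and Putman \cite{CP} and of Lee and Szczarba \cite{LS}; see the note of
Kupers \cite{Kupers}. Both routes rely for $N=5,6,7$ on the machine computation
of the Voronoi complexes by Elbaz-Vincent, Gangl and Soul\'e \cite{EGS}, and
hence on the classification of perfect forms in these ranks.

We keep the reduction, and treat the ranks $5$ to $9$ by one elementary argument.
Call a finite spanning set of lines in $\Z^N$ \emph{unimodular} if every basis of
$\Q^N$ that it contains is a basis of $\Z^N$. We prove that the unimodular sets
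with $N+k$ elements, for $0\le k\le4$, form the beginning of a resolution of
$\St_N$ (Theorem \ref{resolution}). We also prove that such a set has an odd
symmetry as soon as it has nine elements (Proposition \ref{odd}). The five groups
in question therefore vanish already at the level of chains.

Partial resolutions of $\St_N$ by special unimodular sets are known in length $0$
(Ash and Rudolph \cite{AR}), in length $1$ (Bykovski\u{\i} \cite{Byk}, see also
\cite{CP}) and in length $2$ (Br\"uck, Miller, Patzt, Sroka and Wilson
\cite{BMPSW}, with computer assistance). We do not use these results, but we
borrow from \cite{CP,BMPSW} an idea which goes back to Maazen \cite{Maazen}:
filter by the size of one coordinate, and divide by the largest vector. In
\cite{CP,BMPSW} one remainder is chosen in each division, and the resulting
carries are repaired case by case. Our simplification is to allow all unimodular
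sets and all remainders at once. The possible choices then form a cubical complex
whose homology in low degrees is easy to find. Killing generators by
orientation-reversing symmetries is a standard device, used in particular in
\cite{EGS,DEKM}. Deng \cite{Deng} has recently announced vanishing in a much
larger range with rational coefficients; this does not control the torsion which
matters here.

\smallskip
\noindent{\bfseries Organization of paper:}
The complex of unimodular configurations is defined in \S\ref{sec1}, and the odd
symmetries are constructed in \S\ref{sec2}. In \S\ref{sec3} we study the cubical
complexes just mentioned, and in \S\ref{sec4} we deduce the partial resolution.
In \S\ref{sec5} we obtain the vanishing of Steinberg homology, using Borel--Serre
duality for $N\le4$. The passage to $K_8(\Z)$, which follows \cite{DEKM}, is
in~\S\ref{sec6}.

\tableofcontents

\section{Configurations of vectors}\label{sec1}

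\subsection{Unimodular configurations}
Let $L$ be a free abelian group of rank $N\ge1$. A \emph{line} of $L$ is a pair
$\pm v$ of primitive vectors. We represent it by either of them, and change this
choice whenever convenient. A \emph{configuration} is a finite set $S$ of lines
spanning $L\otimes\Q$. Its \emph{corank} is $|S|-N$.

\begin{defi}
A configuration $S$ is \emph{unimodular} if every basis of $L\otimes\Q$ contained
in $S$ is a basis of $L$. Equivalently, $S$ contains a basis of $L$, and the
matrix of $S$ in this basis is \emph{totally unimodular}: all its minors are $0$
or $\pm1$.
\end{defi}

Let $S$ be unimodular, and let $\Rel(S)\subset\Z^S$ be the group of relations
$\sum_{e\in S}c_e\,e=0$. A \emph{circuit} is a primitive relation of minimal
non-empty support; it is determined up to sign by its support. Given a basis
$B\subset S$ and $e\in S\setminus B$, the expression of $e$ in $B$ gives the
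\emph{fundamental circuit} $c^e$, which has coefficient $1$ at $e$. These
circuits form a basis of $\Rel(S)$. Up to sign every circuit is fundamental for
some $B$, so its coefficients are $0$ or $\pm1$.

\subsection{The sharbly complex and the Steinberg module}
Let $\Delta(L)$ be the simplicial complex of all finite sets of lines, and
$\Delta'(L)$ the subcomplex of those which do not span $L\otimes\Q$. The
\emph{sharbly complex} $\Sh(L)$ \cite{LS,AGM} is the oriented chain complex of
the pair $(\Delta(L),\Delta'(L))$, graded by corank. Thus $\Sh_k(L)$ has one
generator $[v_1,\dots,v_{N+k}]$, alternating in its entries, for each
configuration of corank $k$.

The complex $\Delta(L)$ is contractible. Taking spans gives an equivariant
homotopy equivalence from $\Delta'(L)$ to the Tits building of $L\otimes\Q$,
since the lines in any non-zero subspace form a full simplex. By the
Solomon--Tits theorem the reduced homology of the building is concentrated in
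degree $N-2$, where it is the Steinberg module $\St_N$ (with $\St_1=\Z$). Hence
\begin{equation}\label{sharbly}
H_0(\Sh(L))=\St_N,\qquad H_k(\Sh(L))=0\quad\text{for }k>0 .
\end{equation}

\begin{nota}
We write $U(L)\subset\Sh(L)$ for the subcomplex generated by the unimodular
configurations. It is stable under $\GL(L)$.
\end{nota}

\begin{rem}
Unimodular configurations represent the simple regular matroids, and correspond
to a part of the Voronoi decomposition \cite{MV}. Chain complexes of regular
matroids are studied in \cite{BBCMMW,BBZ}; in \cite{BBZ} the small ones without
odd automorphisms are enumerated by computer. None of this is used below.
\end{rem}

\section{Symmetries of small configurations}\label{sec2}

Let $S$ be a unimodular configuration of corank $k$ in $L$. Its \emph{code}
$\cC\subset\F_2^S$ is the space of relations between the images of its elements
in $L/2L$. It has dimension $k$. Its non-zero words have weight at least $3$,
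because any one or two elements of $S$ are part of a basis of $L$.

The next lemma is a form of Camion's theorem on the uniqueness of totally
unimodular signings (cf.\ \S10.1 of \cite{Oxley}).

\begin{lem}\label{lift}
Every permutation $\tau$ of $S$ preserving $\cC$ is induced by an element of
$\GL(L)$.
\end{lem}

\begin{proof}
Let $B\subset S$ be a basis. Then $\tau B$ is independent modulo $2$, hence is a
basis too. The matrix of $(e)_{e\in S}$ in $B$ and that of $(\tau e)_{e\in S}$ in
$\tau B$ are totally unimodular and congruent modulo $2$. It suffices to show
that they differ by sign changes of rows and columns.

Consider the bipartite graph on the rows and columns whose edges are the non-zero
positions, and label each edge by the ratio $\pm1$ of the two entries. A
chordless cycle determines a minor which is a sum of two terms $\pm1$. This minor
must vanish in both matrices, so the labels along the cycle have product $1$.
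Chordless cycles generate all cycles, so the labelling is a coboundary, as
required.
\end{proof}

\begin{prop}\label{odd}
If $k\le4$ and $|S|\ge9$, some element of $\GL(L)$ preserves $S$ and induces an
odd permutation of its lines.
\end{prop}

\begin{proof}
By Lemma \ref{lift} we need an odd permutation preserving $\cC$. For $e\in S$,
let $\lambda_e\in\cC^*$ be the coordinate form $c\mapsto c_e$. If two of these
forms coincide, a transposition will do. Assume therefore that they are distinct.
Then $2^k\ge9$, so $k=4$.

Let $r$ be the number of non-zero $\lambda_e$, and let $w(c)$ be the weight of a
word $c$. A non-zero form equals $1$ on eight words, and two distinct non-zero
forms both equal $1$ on four words. So $\sum w(c)=8r$ and
$\sum w(c)^2=8r+4r(r-1)$, whence
\[
\sum_{c\ne0}\big(w(c)-3\big)\big(w(c)-5\big)=(2r-15)^2>0 .
\]
As non-zero weights are at least $3$, there is a word $c$ with $w(c)\ge6$. In
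other words, at least six of the eight points of the affine space
$H=\{\lambda\in\cC^*:\lambda(c)=1\}$ are coordinate forms.

Suppose that at least seven are. Choose four affinely independent ones
$\lambda_{e_1},\dots,\lambda_{e_4}$; they are a basis of $\cC^*$. The remaining
points of $H$ are the four sums of three of them. Three of these sums are
coordinate forms $\lambda_{f_1},\lambda_{f_2},\lambda_{f_3}$, and after
renumbering they all involve $\lambda_{e_4}$. The set
$S\setminus\{e_1,\dots,e_4\}$ is independent modulo $2$, hence is a basis, and
its fundamental circuits reduce to the basis of $\cC$ dual to the
$\lambda_{e_i}$. Their coefficients at $f_1,f_2,f_3$, suitably ordered, form a
totally unimodular matrix
\[
\begin{pmatrix}\pm1&\pm1&0\\ \pm1&0&\pm1\\ 0&\pm1&\pm1\\ \pm1&\pm1&\pm1\end{pmatrix}.
\]
Change the signs of columns to make the last row $(1,1,1)$. The $2\times2$ minors
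force the two non-zero entries of each other row to be equal. The first three
rows then have determinant $\pm2$, a contradiction.

So exactly two points $a,b$ of $H$ are not coordinate forms. The linear
involution $\lambda\mapsto\lambda+\lambda(c)(a+b)$ of $\cC^*$ fixes the
complement of $H$, exchanges $a$ and $b$, and exchanges the other six points of
$H$ in pairs. It thus permutes the $\lambda_e$ by a product of three
transpositions. Since it is linear, this permutation preserves $\cC$.
\end{proof}

\section{Complexes of roundings}\label{sec3}

\subsection{The cell complex}
In this section we fix a free abelian group $M$ of finite rank, a linear form
$x\colon M\to\R$, and for each primitive $e\in M$ a set $I_e\subset\Z$, such that
$I_{-e}=-I_e$ and
\begin{equation}\label{rounding}
\{h\in\Z:|h-x(e)|<1\}\subset I_e\subset\{h\in\Z:|h-x(e)|\le1\}.
\end{equation}
Thus $I_e$ consists of consecutive integers, and its convex hull contains $x(e)$.

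Let $T$ be a unimodular configuration of corank $p$ in $M$. By a \emph{cube} we
mean a product $\prod_{e\in T}Q_e\subset\R^T$ in which $Q_e$ is either a point of
$I_e$ or the segment between two consecutive points of $I_e$. In the second case
$e$ is a \emph{direction} of the cube. For $c\in\Rel(T)$ and $h\in\R^T$ put
$\langle c,h\rangle=\sum c_eh_e$.

\begin{defi}
The \emph{complex of roundings} $Y(T)$ is the union of the cubes on which
$|\langle c,h\rangle|\le1$ for every circuit $c$ of $T$.
\end{defi}

Replacing $e$ by $-e$ merely reflects one coordinate. If $T\setminus\{e\}$ still
spans, forgetting the coordinate $e$ gives a \emph{projection}
$Y(T)\to Y(T\setminus\{e\})$. When $p=1$, with circuit $\pm c$, we call a
$4$-dimensional cube \emph{balanced} if its directions lie in the support of $c$
and $\langle c,\cdot\rangle$ vanishes at its centre.

\begin{example}\label{sphere}
On a balanced cube $Q$ there are coordinates $t\in[0,1]^4$ in which
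$\langle c,\cdot\rangle=t_1+t_2+t_3+t_4-2$. Hence $Y(T)\cap Q$ is the union of
the twelve squares $\{t_i=0,\ t_j=1\}$. This is a $2$-sphere, the surface of a
rhombic dodecahedron.
\end{example}

\subsection{Homology in low degrees}

\begin{prop}\label{Y}
The complex $Y(T)$ has the following properties.
\begin{enumerate}
\item It is non-empty, and it is contractible if $p=0$.
\item It is connected if $p\le3$.
\item $H_1(Y(T))=0$ if $p\le2$.
\item If $p=1$, the spheres $Y(T)\cap Q$, with $Q$ balanced, generate
$H_2(Y(T))$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The linear forms on $M$ whose value at each $e\in T$ lies in the convex hull
of $I_e$ make up a bounded polytope, which contains $x$. A vertex $x_0$ of this
polytope is integral on a basis contained in $T$, hence on $M$. Then
$o=(x_0(e))_{e\in T}$ is a vertex of $Y(T)$, with $\langle c,o\rangle=0$ for
every relation $c$. If $p=0$, then $Y(T)$ is a product of intervals.

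\smallskip
For the other assertions we use descending links, as in \cite{BB}. Each cube has
a unique vertex farthest from $o$ for the $\ell^1$-distance. We build $Y(T)$ by
adding its vertices in order of distance from $o$, each together with the cubes
of which it is the farthest vertex.

Let $P\subset\Hom(\Rel(T),\Z)$ be the set of forms whose value on every circuit
is $0$ or $\pm1$. It contains $0$ and the forms $\pm g_e$, where $g_e(c)=c_e$.
Given a vertex $h\ne o$ of $Y(T)$, choose the signs of the elements of $T$ so
that all $m_e=h_e-o_e$ are non-negative, and put
\[
A=\{e\in T:m_e>0\},\qquad y=\sum_{e\in A}m_e\,g_e=\langle\,\cdot\,,h\rangle\in P .
\]
The cubes added with $h$ are the $h-[0,1]^J$, where $J\subset A$ is such that
\[
y-\sum_{e\in J'}g_e\in P\qquad\text{for all }J'\subset J .
\]
The non-empty sets $J$ of this kind form a simplicial complex $D(h)$, and adding
$h$ attaches a cone over $D(h)$. So (2) will follow if every $D(h)$ is non-empty,
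and (3) if every $D(h)$ is moreover connected.

\smallskip
(2) If $y=0$, every $e\in A$ is a vertex of $D(h)$. Otherwise Carath\'eodory's
theorem gives $y=t_1g_{e_1}+\dots+t_rg_{e_r}$ with $e_i\in A$, $t_i>0$ and the
$g_{e_i}$ linearly independent, so that $1\le r\le p$. This independence means
that $T\setminus\{e_1,\dots,e_r\}$ contains a basis. Evaluating on its
fundamental circuits we find $t_i=y(c^{e_i})$, so $t_i=1$. If $r\le2$, then
$y-g_{e_1}\in P$ and $e_1$ is a vertex.

Let $r=p=3$. If $e_1$ is not a vertex, some circuit $c$ has $c_{e_2}=c_{e_3}=1$,
and $y(c)\le1$ forces $c_{e_1}=-1$. Thus $-c^{e_1}+c^{e_2}+c^{e_3}$ is a circuit.
If $e_2$ is not a vertex either, $c^{e_1}-c^{e_2}+c^{e_3}$ is a circuit as well.
These two circuits are congruent modulo $2$, so they have the same support. This
is impossible, as they are not proportional.

\smallskip
(3) If $T=T_1\sqcup T_2$ and every circuit is supported in one of the parts, then
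$Y(T)=Y(T_1)\times Y(T_2)$, where $T_i$ is viewed in the summand of $M$ it
generates. By (1), (2) and the K\"unneth formula, we may assume in (3) and (4)
that $p\ge1$ and that $T$ has no such decomposition into non-empty parts. In
particular no $g_e$ is zero.

Let $p=1$, with circuit $c$, and put $A^\pm=\{e\in A:c_e=\pm1\}$. Choose the sign
of $c$ so that $y(c)=\sum m_ec_e$ is $0$ or $1$. If $y(c)=0$, both $A^+$ and
$A^-$ are non-empty, and $D(h)$ is the complete bipartite graph on them. If
$y(c)=1$, then $D(h)$ is the complete graph on $A^+\neq\emptyset$. Both graphs
are connected.

Let $p=2$. The supports of the two fundamental circuits $c,c'$ of a basis have a
common element $e$; change a sign so that $c_e=-c'_e$. Then $c+c'$ generates the
relations vanishing at $e$, so it is a circuit, whereas $c-c'$ has a coefficient
$\pm2$. Every circuit is a combination of $c,c'$ with coefficients $0,\pm1$, so
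the circuits are $\pm c$, $\pm c'$ and $\pm(c+c')$. Hence $P$ consists of $0$ and
the six roots of a root system of type $A_2$, and each $g_e$ is a root. There are
two cases.
\begin{itemize}
\item If $y=0$, every $e\in A$ is a vertex, and $e,f$ are joined unless $g_e$ and
$g_f$ have positive scalar product. If $D(h)$ were disconnected, the sum
$\sum m_eg_e=0$ would split into two opposite vectors with positive scalar
product.
\item If $y$ is a root, write $y=\alpha+\beta$ with $\alpha,\beta$ its
neighbouring roots. The vertices are the $e\in A$ with
$g_e\in\{y,\alpha,\beta\}$. A vertex of type $y$ is joined to all the others, and
every vertex of type $\alpha$ is joined to every vertex of type $\beta$. The
other roots are $-y,-\alpha,-\beta$, so the equality $y=\sum m_eg_e$ shows that
either type $y$ occurs, or both types $\alpha$ and $\beta$ do.
\end{itemize}
In each case $D(h)$ is connected.

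\smallskip
(4) Let $Y_{<h}\subset Y_{\le h}$ be the complexes before and after $h$ is added.
The sequence
\[
H_2(Y_{<h})\to H_2(Y_{\le h})\to H_1(D(h))
\]
is exact. If $y(c)=0$, the last group is generated by quadrilaterals with
vertices $e_1,e_2\in A^+$ and $e_3,e_4\in A^-$. If $y(c)=1$, it is generated by
triangles with vertices $e_1,e_2,e_3\in A^+$; given such a triangle, the equality
$\sum m_ec_e=1$ provides an element $e_4\in A^-$. In both cases
$Q=h-[0,1]^{\{e_1,\dots,e_4\}}$ is a balanced cube. The sphere $Y(T)\cap Q$ lies
in $Y_{\le h}$, and the link of $h$ in it is the given quadrilateral or triangle.
So its class maps to the given generator, up to sign, and (4) follows by
induction.
\end{proof}

\subsection{Adding a chord}
The spheres of Example \ref{sphere} will be eliminated by cutting the circuit in
two.

\begin{lem}\label{chord}
Let $p=1$ and let $Q$ be a balanced cube. There are a unimodular configuration
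$T'=T\cup\{f\}$ of corank $2$ and a sphere in $Y(T')$ which projects
homeomorphically onto $Y(T)\cap Q$, and whose projection to
$Y(T'\setminus\{e\})$ is null-homotopic for every $e\in T$ such that
$T'\setminus\{e\}$ spans.
\end{lem}

\begin{proof}
Choose signs so that the circuit of $T$ reads $\sum_{e\in C}e=0$. Let $z$ be the
centre of $Q$ and put $\xi_e=z_e-x(e)$. Then $\sum_{e\in C}\xi_e=0$. By
\eqref{rounding} we have $|\xi_e|\le1$ for all $e$, and $|\xi_e|\le\frac12$ for
the four directions of $Q$.

There is a subset $C'\subset C$ containing exactly two directions and such that
$|\sum_{e\in C'}\xi_e|<1$. Indeed some pair of directions will do, unless their
four values $\xi_e$ are all $\frac12$ or all $-\frac12$. In that case take any
pair, together with an element of $C$ at which $\xi$ has the opposite sign. Put
\[
f=\sum_{e\in C'}e,\qquad t=\sum_{e\in C'}z_e\in\Z .
\]
Pick $e_0\in C\setminus C'$. In the basis $T\setminus\{e_0\}$, the vectors $f$
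and $-e_0$ have coordinates $0$ or $1$, with strictly nested supports of size at
least $2$. So $f$ is a new line and $T'$ is unimodular. Since $|t-x(f)|<1$, we
have $t\in I_f$.

Up to sign $T'$ has two circuits besides that of $T$, and they give the functions
\[
\sum_{e\in C'}h_e-h_f\qquad\text{and}\qquad\sum_{e\in C\setminus C'}h_e+h_f .
\]
Each vanishes at the centre of $Q\times\{t\}$ and involves two of its directions,
so has absolute value at most $1$ on this whole cube. Hence the sphere
$(Y(T)\cap Q)\times\{t\}$ lies in $Y(T')$. If $e\in T$ and $T'\setminus\{e\}$
spans, then $e\in C$, and only one of the two new circuits remains in
$T'\setminus\{e\}$. The projection of the whole cube $Q\times\{t\}$ therefore
lies in $Y(T'\setminus\{e\})$, and it is contractible.
\end{proof}

\section{A partial resolution of the Steinberg module}\label{sec4}

\begin{thm}\label{resolution}
For $L$ of any rank $N\ge1$, the sequence of $\GL(L)$-modules
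\[
U_4(L)\to U_3(L)\to U_2(L)\to U_1(L)\to U_0(L)\to\St_N\to0
\]
is exact.
\end{thm}

\begin{proof}
By \eqref{sharbly} we must show that $U(L)\to\Sh(L)$ is an isomorphism on $H_k$
for $k\le3$. For $N=1$ the two complexes are equal. Let $N\ge2$ and argue by
induction.

\smallskip\noindent\emph{The filtration.}
Fix a non-zero linear form $\varphi\colon L\to\Z$, and well-order the lines so
that $|\varphi(w)|<|\varphi(v)|$ implies $w<v$. Filter both complexes by the
largest line of a configuration. The graded pieces $U^v\subset\Sh^v$ are
generated by the configurations whose largest line is $v$, and their differential
omits the lines other than $v$. They are zero if $\varphi(v)=0$, since
configurations span.

Suppose $\varphi(v)\ne0$, and write $L=M\oplus\Z v$. For $e\in M$ primitive put
\[
x(e)=-\varphi(e)/\varphi(v),\qquad I_e=\{h\in\Z:e+hv<v\}.
\]
As $|\varphi(e+hv)|=|\varphi(v)|\,|h-x(e)|$, condition \eqref{rounding} holds.
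For a line $w\ne v$ let $\pi w$ be the line of $M$ through its projection. Then
$[w_1,\dots,w_r,v]\mapsto[\pi w_1,\dots,\pi w_r]$, where symbols with a repeated
line are zero, is a chain map $\pi\colon\Sh^v\to\Sh(M)$.

This map is a quasi-isomorphism. Indeed, $\Sh^v$ is the chain complex of the full
simplex on the lines $w<v$, relative to the inverse image of $\Delta'(M)$. No
$I_e$ is empty, so $\pi$ has a section $s$ on vertices. For every simplex $W$ the
simplex $W\cup s\pi W$ has the same image as $W$, so $s\pi$ is contiguous to the
identity as a map of pairs.

\smallskip\noindent\emph{The complex $U^v$.}
Let $S$ be unimodular with largest line $v$. Every independent subset of $S$ is
part of a basis of $L$, so
\[
S=\{v\}\cup\{e+hv:e\in T,\ h\in F_e\}
\]
for a unimodular configuration $T$ in $M$ and non-empty sets $F_e\subset I_e$.

Conversely, let $S$ be of this form, and consider the determinant of $N$ of its
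vectors. It vanishes unless $N-1$ of them project to a basis contained in $T$. In
that case it is $\pm1$ if the remaining vector is $v$. It is $\pm(h-h')$ if two
of the vectors are $e+hv$ and $e+h'v$. Otherwise it is $\pm\langle c,h\rangle$,
where $c$ is the fundamental circuit of the remaining projection and the $h_e$
are the coefficients of $v$. All $h\ne h'$ in $F_e$ occur in this way, and so do
all circuits $c$ with all $h\in\prod F_e$. Therefore \emph{$S$ is unimodular if
and only if $\prod F_e$ is the set of vertices of a cube of $Y(T)$}.

If $T$ has corank $p$ and the cube has dimension $q$, then $S$ has corank $p+q$.
Omitting one of two lifts of $e$ gives a facet of the cube. Omitting the only
lift of $e$ gives its projection to $Y(T\setminus\{e\})$, or zero if
$T\setminus\{e\}$ does not span. So, with the usual signs, $U^v$ is the total
complex of a double complex whose $p$-th column is the sum of the cellular chain
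complexes of the $Y(T)$ with $T$ of corank $p$. We obtain a spectral sequence
\[
E^1_{pq}=\bigoplus_{T\text{ of corank }p}H_q(Y(T))\ \Longrightarrow\ H_{p+q}(U^v),
\]
in which $d^1$ is the signed sum of the projections.

By Proposition \ref{Y}\,(1) and (2), the map $E^1_{p0}\to U_p(M)$ induced by
$\pi$ is onto for all $p$ and bijective for $p\le3$. So $E^2_{p0}=H_p(U(M))$ for
$p\le3$. By (1) and (3), the groups $E^1_{0q}$ for $q>0$, $E^1_{11}$ and
$E^1_{21}$ vanish. By (4) and Lemma \ref{chord}, the differential
$E^1_{22}\to E^1_{12}$ is onto. Thus $E^2_{pq}=0$ whenever $q>0$ and $p+q\le3$,
and $\pi\colon U^v\to U(M)$ is an isomorphism on $H_k$ for $k\le3$.

\smallskip\noindent\emph{Conclusion.}
By the induction hypothesis for $M$, the inclusion $U^v\to\Sh^v$ is an
isomorphism on $H_k$ for $k\le3$. Moreover $H_4(\Sh^v)=H_4(\Sh(M))=0$. Hence
$H_k(\Sh^v/U^v)=0$ for all $v$ and all $k\le4$. Consequently a non-zero cycle of
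$\Sh(L)/U(L)$ of degree $k\le4$, in which the largest line is $v$, is homologous
to a cycle involving only lines smaller than $v$. The lines are well-ordered, so
after finitely many such steps we reach zero. Thus $H_k(\Sh(L)/U(L))=0$ for
$k\le4$, which proves the theorem.
\end{proof}

\section{Homology of modular groups}\label{sec5}

\begin{nota}
We say that a statement about abelian groups holds \emph{modulo $\cS_n$} if it
holds after inverting the primes $\le n$.
\end{nota}

\subsection{Steinberg homology in low degrees}

\begin{thm}\label{vanishing}
If $0\le k\le4$ and $N+k\ge9$, then $H_k(\GL_N(\Z);\St_N)=0$ modulo $\cS_{N+1}$.
\end{thm}

\begin{proof}
Put $\Gamma=\GL_N(\Z)$ and $R=\Z[1/(N+1)!]$. The stabilizer of a configuration is
finite. Its order is invertible in $R$, since an element of $\Gamma$ of prime
order $\ell$ has a minimal polynomial of degree at least $\ell-1$. Each
$U_j(\Z^N)\otimes R$ is a sum of modules induced from sign characters of such
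stabilizers, hence is a projective $R[\Gamma]$-module. By Theorem
\ref{resolution}, these modules for $j\le4$ are the first terms of a projective
resolution of $\St_N\otimes R$. So $H_k(\Gamma;\St_N)\otimes R$ is a subquotient
of the coinvariants $(U_k(\Z^N)\otimes R)_\Gamma$. In the latter group every
generator equals its negative, by Proposition \ref{odd}, and is therefore zero.
\end{proof}

\subsection{Borel--Serre duality}
Let $\tilde\Z$ denote $\Z$ with $\GL_N(\Z)$ acting through $\det^{N-1}$. The
duality theorem of Borel and Serre (\S11 of \cite{BS}; see Chapter X of
\cite{Brown} for groups with torsion) gives, for all $k$,
\begin{equation}\label{duality}
H_k(\GL_N(\Z);\St_N)\cong H^{N(N-1)/2-k}(\GL_N(\Z);\tilde\Z)
\quad\text{modulo }\cS_{N+1}.
\end{equation}

\begin{cor}\label{diagonal}
For $1\le N\le9$ we have $H_{9-N}(\GL_N(\Z);\St_N)=0$ modulo $\cS_7$.
\end{cor}

\begin{proof}
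The primes $\le N+1$ are at most $7$. For $N\ge5$ apply Theorem \ref{vanishing}.
For $N\le4$ use \eqref{duality}, where the cohomological degree is
$N(N+1)/2-9$. This is negative for $N\le3$, and equal to $1$ for $N=4$. Modulo
$\cS_2$, the group $H^1(\GL_4(\Z);\tilde\Z)$ embeds in
$H^1(\SL_4(\Z);\Z)$, which is zero because $\SL_4(\Z)$ is perfect.
\end{proof}

\begin{rem}
By \eqref{duality}, Theorem \ref{vanishing} also says that
$H^{N(N-1)/2-k}(\GL_N(\Z);\tilde\Z)$ vanishes modulo $\cS_{N+1}$ for $1\le k\le4$
and every $N\ge8$. The corresponding Steinberg homology groups are studied in
\cite{DEKM} in the range $N+k\le12$.
\end{rem}

\section{Application to the K-theory of the integers}\label{sec6}

\subsection{The homology of $B\mathcal Q$}
Let $\mathcal Q$ be Quillen's $Q$-construction on finitely generated free abelian
groups. Its classifying space is a connected infinite loop space, and
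$K_8(\Z)=\pi_9(B\mathcal Q)$. It is the union of the spaces $B\mathcal Q_N$ given
by the objects of rank at most $N$, and $B\mathcal Q_0$ is a point. Theorem 3 of
\cite{Quillen} provides exact sequences
\begin{equation}\label{rank}
H_m(B\mathcal Q_{N-1};\Z)\to H_m(B\mathcal Q_N;\Z)\to H_{m-N}(\GL_N(\Z);\St_N).
\end{equation}

\begin{prop}\label{HBQ}
We have $H_9(B\mathcal Q;\Z)=0$ modulo $\cS_7$.
\end{prop}

\begin{proof}
For $m=9$ the last term of \eqref{rank} vanishes modulo $\cS_7$: by Corollary
\ref{diagonal} if $N\le9$, and because the degree is negative if $N>9$. Conclude
by induction on $N$ and pass to the union.
\end{proof}

\subsection{From homology to homotopy}
For the small primes we quote two known facts, which the earlier proofs also
require:
\begin{enumerate}
\item[(a)] for $j>0$, the group $K_{8j}(\Z)$ has no $2$-torsion \cite{RW};
\item[(b)] for $j>0$ and $\ell$ an odd regular prime, the group $K_{2j}(\Z)$ has
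no $\ell$-torsion (\S VI.10 of \cite{Weibel}).
\end{enumerate}

\begin{thm}\label{K8}
We have $K_8(\Z)=0$.
\end{thm}

\begin{proof}
Write $B\mathcal Q=\Omega^\infty\mathbf X$. The counit
$\Sigma^\infty B\mathcal Q\to\mathbf X$ shows that $\pi_9(B\mathcal Q)$ is a
direct summand of the stable homotopy group $\pi_9^s(B\mathcal Q)$. By Serre
\cite{Serre}, the positive stable stems are finite and have no $\ell$-torsion
below degree $2\ell-3$. So they vanish modulo $\cS_7$ in degrees $1$ to $9$, and
the Atiyah--Hirzebruch spectral sequence gives
$\pi^s_9(B\mathcal Q)\cong H_9(B\mathcal Q;\Z)$ modulo $\cS_7$. By Proposition
\ref{HBQ}, every element of $K_8(\Z)$ is therefore killed by a power of
$2\cdot3\cdot5\cdot7$. The primes $3$, $5$ and $7$ are regular, so (a) and (b)
show that $K_8(\Z)=0$.
\end{proof}

\begin{rem}
Through the work of Kurihara \cite{Kurihara}, Theorem \ref{K8} gives one case of
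the Kummer--Vandiver conjecture, as explained in \cite{DEKM}: for every prime
$\ell>3$, the $\ell$-part of the class group of $\Q(\zeta_\ell)$ has trivial
$\omega^{\ell-5}$-eigenspace, where $\omega$ is the Teichm\"uller character.
\end{rem}

\end{document}
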